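\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\claim}[2]{\medskip\noindent\textbf{Claim #1:} #2\par\smallskip}

\title[A twisted Hilbert space with the property $(H)$]{A TWISTED HILBERT SPACE WITH THE PROPERTY $(H)$ AND WITHOUT THE APPROXIMATION PROPERTY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a twisted Hilbert space $Z$ in which all normalized unconditional sequences, finite or infinite, are uniformly Euclidean, and which fails the approximation property. Thus Pisier's property $(H)$ does not imply weak Hilbert. Two general theorems delimit the example. First, a space has the property $(H)$ exactly when it is asymptotically Hilbertian with linear growth; consequently, $X$ is weak Hilbert if and only if both $X$ and $X^*$ have the property $(H)$. Second, a space whose $n$-dimensional subspaces are $O(\log^*n)$-Euclidean is HAPpy, whereas for any $\alpha>1$ those of $Z$ can be made $O((\log^*n)^\alpha)$-Euclidean.
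\end{abstract}

\maketitle

\section{Introduction}
A twisted Hilbert space is a Banach space containing a Hilbertian subspace with Hilbertian quotient. By the work of Enflo, Lindenstrauss and Pisier \cite{ELP} and of Kalton and Peck \cite{KP}, such a space need not be Hilbertian. One may then ask where these spaces can lie in the scale
$$\text{weak Hilbert}\ \Longrightarrow\ \text{property }(H)\ \Longrightarrow\ \text{asymptotically Hilbertian}.$$
Su\'arez \cite{Su} found a nontrivial one, $Z(\mathcal T^2)$, that is weak Hilbert. Morales and Su\'arez \cite[Theorem 1]{MS} found another, $Z(\mathcal J)$, that is asymptotically Hilbertian and not weak Hilbert, because it fails the property $(H)$. Their example shows that the second implication is strict. Whether the first one is strict is a question that goes back to Pisier's paper \cite{P88}. Nielsen and Tomczak-Jaegermann \cite{NT} proved that it is an equivalence for Banach lattices, and we know of no answer in general.

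Our main example, Theorem \ref{main}, answers this question. It is a twisted Hilbert space $Z$ with much more than the property $(H)$: every normalized $\lambda$-unconditional sequence in $Z$ is equivalent to an orthonormal one, with a constant depending only on $\lambda$. And it fails much more than being weak Hilbert, since it lacks the approximation property. As far as we know, no twisted Hilbert space without the approximation property, and no non-Hilbertian space with this behaviour of unconditional sequences, had been found before.

The example also improves the known estimates. Write $H_X(n,K)$ for the least codimension of a subspace of $X$ whose $n$-dimensional subspaces are all $K$-Euclidean. The proof in \cite{MS} gives $n^{O(\log n)}$ for $Z(\mathcal J)$. Casazza, Garc\'ia and Johnson \cite{CGJ} obtained $n^{\log\log n}$ for an asymptotically Hilbertian space without the approximation property. Here $H_Z(n,K)\le n$.

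This linear growth is forced. Theorem \ref{char} shows that the property $(H)$ is equivalent to linear, or just polynomial, growth of $H_X(n,K)$. In particular weak Hilbert spaces have linear growth, as was expected in \cite{CGJ}. It also follows that a space isomorphic to its dual has the property $(H)$ only if it is weak Hilbert. So an example like $Z$ cannot be one of the derived spaces considered in \cite{MS}.

Our last result concerns the theorem of Johnson and Szankowski \cite{JS} that $X$ is HAPpy if the Euclidean distortion $d_n(X)$ of its $n$-dimensional subspaces grows slowly enough. This is how the HAPpy twisted Hilbert spaces of \cite{MS} are obtained. It is asked in \cite{JS} whether $d_n(X)=o(\log n)$ is slow enough. The space $Z$ shows that it is not. Together with Theorem \ref{happy}, it shows that $d_n(X)=O((\log^*n)^\alpha)$ implies that $X$ is HAPpy precisely when $\alpha\le1$.

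Section \ref{back} collects the definitions and the results that we quote. Sections \ref{example}, \ref{propH} and \ref{sechappy} contain one theorem each, and their proofs are independent. The last section places the examples in the scale above.

\section{Background}\label{back}
Scalars may be real or complex. We write $|\cdot|$ for Euclidean norms, $\#$ for cardinality, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\eps_i$ for independent random signs. For a random vector, $\|\xi\|_{L_2}=(\E\|\xi\|^2)^{1/2}$. The notation $\alpha\sim_K\beta$ means $K^{-1}\beta\le\alpha\le K\beta$. The letter $C$ denotes constants that may change from line to line. Logarithms written $\log$ have base $2$. Put $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$, and let $\log^*n$ be the least $j$ with $\tow(j)\ge n$.

Let $d_n(X)$ be the supremum of the Banach--Mazur distances $d(E,\ell_2^{\dim E})$ over the subspaces $E\subseteq X$ with $\dim E\le n$. Let $\tau_n(X)$ be the least $\tau$ such that
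$$\Big\|\sum_{i\le n}\eps_ix_i\Big\|_{L_2}\sim_\tau\Big(\sum_{i\le n}\|x_i\|^2\Big)^{1/2},\qquad x_1,\dots,x_n\in X.$$
We shall use
\begin{equation}\label{basic}
\tau_n\le d_n\le\sqrt n,\qquad \tau_{mn}\le\tau_m\tau_n,\qquad d_n\le C\tau_n^2 .
\end{equation}
The last inequality combines Kwapie\'n's theorem with Tomczak-Jaegermann's theorem that the type $2$ and cotype $2$ constants of an $n$-dimensional space are computed, up to an absolute factor, on $n$ vectors; see \cite{TJ}.

\subsection{Background on Hilbert-like properties}
A sequence $(u_i)$ is \emph{$\lambda$-unconditional} if $\|\sum\pm a_iu_i\|\le\lambda\|\sum a_iu_i\|$ for all signs and scalars. In that case, separating real and imaginary parts gives
\begin{equation}\label{unc}
\sum_i|f(u_i)|\le2\lambda\Big\|\sum_i\eps_iu_i\Big\|_{L_2},\qquad \|f\|\le1.
\end{equation}
A space has the \emph{property $(H)$} if $\|\sum_{i\le n}u_i\|\sim_{K(\lambda)}\sqrt n$ for all normalized $\lambda$-unconditional sequences. Such a space does not contain $\ell_p^n$ uniformly for any $p\ne2$. By the Maurey--Pisier theorems \cite{MP}, it therefore satisfies
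\begin{equation}\label{near}
\tau_n(X)\le C_\eta n^\eta\quad\text{for every }\eta>0,
\end{equation}
and its Gaussian and Rademacher averages are equivalent.

As in \cite{CGJ}, $H_X(n,K)$ is the least codimension of a subspace $Y$ with $d_n(Y)\le K$. The space $X$ is \emph{asymptotically Hilbertian} if, for some $K$, this is finite for all $n$.

A space has \emph{weak cotype $2$} if every finite dimensional subspace $E$ has a uniformly Euclidean subspace of dimension at least a fixed proportion of $\dim E$. It is \emph{weak Hilbert} if these subspaces can also be taken uniformly complemented. We quote the following from \cite[Chapters 10--15]{P89}. A space $X$ is weak Hilbert if and only if it has nontrivial type and both $X$ and $X^*$ have weak cotype $2$. Duals of weak Hilbert spaces are weak Hilbert. Weak Hilbert spaces have the property $(H)$ and the approximation property.

\subsection{Background on the approximation property}
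A space $X$ has the (\emph{compact}) \emph{approximation property} if its identity is a limit of finite rank (compact) operators, uniformly on compact sets. It is \emph{HAPpy} if all its subspaces have the approximation property.

Let $\mathcal N(X)$ be the space of functionals on $\mathcal L(X)$ of the form $T\mapsto\sum_rf_r(Tx_r)$ with $\sum\|f_r\|\|x_r\|<\infty$, normed by the infimum of these sums. It is complete, and its elements are continuous for uniform convergence on compact sets \cite[Proposition 1.e.3]{LT}. Suppose that $U$ maps $X$ into a Hilbert space, $V$ maps a Hilbert space into $X$, and $R$ is a finite rank operator between these Hilbert spaces. The singular value decomposition of $R$ gives
\begin{equation}\label{nuc}
\|T\mapsto\tr(UTVR)\|_{\mathcal N}\le\|U\|\|V\|\sqrt{\operatorname{rank}R}\,\|R\|_{HS}.
\end{equation}

\section{A space with the property $(H)$ that is not weak Hilbert}\label{example}

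\begin{theorem}\label{main}
Let $1\le\delta_1\le\delta_2\le\cdots$ satisfy $\sum1/\delta_j<\infty$. There is a separable twisted Hilbert space $Z$ with the following properties, where $C$ is absolute.
\begin{enumerate}
\item[(A)] Every normalized $\lambda$-unconditional sequence $(u_r)$ in $Z$ satisfies $\|\sum a_ru_r\|\sim_{\Lambda}|a|$ with $\Lambda=C\lambda\sqrt{\log2\lambda}$.
\item[(B)] $H_Z(n,C)\le n$ and $d_n(Z)\le C\delta_{\log^*n}$ for all $n\ge2$.
\item[(C)] $Z$ fails the compact approximation property.
\end{enumerate}
In particular, $Z$ has the property $(H)$, has no basis and is not a weak Hilbert space.
\end{theorem}

The twisting map will be a sum of bounded maps, which are nonlinear in very different dimensions. Many of them push in a common direction, and this destroys the approximation property. On an unconditional sequence, however, their nonlinear parts depend on disjoint sets of signs and so are orthogonal.

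\subsection{The building block}
We apply a truncated Kalton--Peck map \cite{KP} to the coefficients of a vector with respect to an overcomplete system. Part (ii) below is the usual Kalton--Peck duality estimate. Part (iii) is a change of density, in the spirit of the arguments for Orlicz spaces in \cite{JS,RK}.

\begin{lemma}\label{block}
Let $s\ge3$ be an integer and let $(x_i)_{i\in A}$ be finitely many unit vectors of a Euclidean space, with $|\langle x_i,x_{i'}\rangle|\le s^{-4}$ for $i\ne i'$. Put $\chi(t)=\max\{0,1+\ln t/\ln s\}$ and $\chi(0)=0$. Define $\Omega0=0$ and
$$\Omega x=\sum_i\langle x,x_i\rangle\,\chi\Big(\frac{|\langle x,x_i\rangle|}{|x|}\Big)e_i\in\ell_2(A),\qquad \Phi e=\sum_ie(i)\chi(|e(i)|)x_i ,$$
where $e\in\ell_2(A)$ and $|e|\le1$. Then $\Omega$ is homogeneous, and:
\begin{enumerate}
\item[(i)] $\Omega x_i=e_i$, $\Phi e_i=x_i$ and $|\Omega x|\le\sqrt2|x|$.
\item[(ii)] $|\langle\Omega x,e\rangle-\langle x,\Phi e\rangle|\le2|x|/\ln s$.
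\item[(iii)] If $\dim E\le m\le s$, there is a linear map $L:E\to\ell_2(A)$ with $|\Omega x-Lx|\le\frac{2+\ln m}{\ln s}|x|$ on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\#A'\le s^4$, the Gram matrix of $(x_i)_{i\in A'}$ has norm at most $2$, so
$$\sum_{i\in A'}|\langle x,x_i\rangle|^2\le2|x|^2.$$
Let $E$ be as in (iii), and let $\omega_i$ be the length of the orthogonal projection of $x_i$ onto $E$. Summing over an orthonormal basis of $E$ gives $\sum_{A'}\omega_i^2\le2m$. Since $2ms^2\le s^4$, the set $A_E=\{i:\omega_i>1/s\}$ has fewer than $2ms^2$ elements.

Let $|x|=1$ and $t_i=|\langle x,x_i\rangle|$. By the case $m=1$, fewer than $2s^2$ of the $t_i$ exceed $1/s$. As $\chi$ vanishes on $[0,1/s]$, $\chi\le1$ on $[0,1]$ and $\chi(1)=1$, we get (i).

For the rest we use $|\chi(t)-\chi(t')|\le|\ln(t/t')|/\ln s$. With $a_i=|e(i)|$, the left side of (ii) is at most $\sum t_ia_i|\chi(t_i)-\chi(a_i)|$. This sum has at most $3s^2\le s^4$ nonzero terms. Since $ta|\ln(t/a)|\le(t^2+a^2)/2$, it is at most $3/(2\ln s)$.

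For (iii) take $Lx=\sum\langle x,x_i\rangle\chi(\omega_i)e_i$. If $x\in E$ and $|x|=1$, then $t_i\le\omega_i$, so $\Omega x-Lx$ is supported on $A_E$. For $t_i>0$ its $i$-th coordinate has modulus at most
$$\frac{t_i\ln(\omega_i/t_i)}{\ln s}\le\frac{t_i\ln\sqrt m+\omega_i/\sqrt m}{\ln s}.$$
Its norm is therefore at most $\sqrt2(\ln\sqrt m+1)/\ln s$.
\end{proof}

\subsection{The space}
Put $B_j=\min\{j^4,\lceil\delta_{\lceil j/2\rceil}\rceil^2\}$. This sequence is nondecreasing and $\sum B_j^{-1/2}<\infty$. Split $\mathbb N$ into consecutive intervals $I_1,I_2,\dots$ with $\#I_j=B_j$, and let $I_0=\emptyset$.

Let $\nu_1=100$, $\nu_2=1000$, $\nu_{j+2}=2^{\nu_j}$, and define $n_j$ by $\log\log n_j=\nu_j$. Thus $n_{j+2}=2^{n_j}$. By induction, $\nu_j\ge(j+2)^4$ and $\nu_{j+1}\ge2^{j^4}\nu_j$: check $j=1,2$ directly, and use $\nu_{j+3}/\nu_{j+2}=2^{\nu_{j+1}-\nu_j}\ge2^{\nu_j}$. If $b$ is the $r$-th element of $I_j$, define $s_b$ by $\log\log s_b=2^{r-1}\nu_j$. With $s_0=2$, put
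$$k_b=s_b^{10},\qquad m_b=s_{b-1}^{31}.$$
We have $\log s_b\ge(\log s_{b-1})^2$ and $\log s_b\ge2^{100b}$. Hence
\begin{equation}\label{par}
\max\Big\{3,\sum_{a<b}k_a^3\Big\}\le m_b\le s_b,\qquad\frac{2+\ln m_b}{\ln s_b}\le\frac{34}{\sqrt{\log s_b}}\le4^{-b}.
\end{equation}

Let $G$ be the Hilbert sum of the spaces $G_b=\ell_2^{k_b}$, with coordinate projections $P_b$. Write
$$Q_j=\sum_{b\in I_j}P_b,\qquad\Gamma_j=\sum_{b\in I_j}k_b^{-1}P_b,\qquad K_j=\operatorname{rank}(Q_{j-1}+Q_j).$$
Let $A$ be the disjoint union of sets $A_j$ of cardinality $N_j=n_{j+1}$. If $b=\max I_j$, then $K_j\le s_b^{11}$ and $N_j=s_{b+1}\ge s_b^{100}$. So
\begin{equation}\label{par2}
B_j\le K_j\le N_j^{1/8}.
\end{equation}

For $b\in I_j$ and $i\in A_j\cup A_{j+1}$, choose $x_{b,i}\in G_b$ independently and uniformly from $k_b^{-1/2}\{-1,1\}^{k_b}$. For $i\in A_j$ put $w_i=\sum_{b\in I_{j-1}\cup I_j}x_{b,i}$. Define $W_j:\ell_2(A_j)\to G$ by $W_je_i=w_i$, and let
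$$\Delta_j=N_j^{-1}W_jW_j^*-\Gamma_{j-1}-\Gamma_j.$$
With positive probability we have, for all $b$, all $i\neq i'$ and all $j$,
\begin{equation}\label{random}
|\langle x_{b,i},x_{b,i'}\rangle|\le s_b^{-4},\qquad\|\Delta_j\|_{HS}\le N_j^{-1/4}.
\end{equation}
Indeed, for $b\in I_j$ there are at most $(2n_{j+2})^2\le4^{s_b+1}$ pairs $i,i'$, and each fails with probability at most $2e^{-s_b^2/2}$ by Hoeffding's inequality. Next, $\Delta_j$ is an average of $N_j$ independent centred operators, so $\E\|\Delta_j\|_{HS}^2\le4B_j^2/N_j$. By \eqref{par2}, the second condition fails with probability at most $4N_j^{-1/4}$. All these probabilities add up to less than $1$. We fix vectors satisfying \eqref{random}.

For $b\in I_j$, let $\Omega_b:G_b\to\ell_2(A_j\cup A_{j+1})$ and $\Phi_b$ be the maps of Lemma \ref{block} for $s_b$ and $(x_{b,i})_i$. For $x\in G$, and for finitely supported $e\in\ell_2(A)$ with $|e|\le1$, put
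$$\Omega x=\sum_b\Omega_b(P_bx),\qquad\Phi e=\sum_j\sum_{b\in I_j}\Phi_b(e|_{A_j\cup A_{j+1}}).$$
The first sum is finite in each coordinate, and the second is finite. Let $Z$ be the space of pairs $(y,x)$, with $y$ a scalar function on $A$ and $x\in G$, for which
$$\|(y,x)\|=|x|+\sup_e|\langle y,e\rangle-\langle x,\Phi e\rangle|<\infty.$$
This is a norm. By Lemma \ref{block}(ii) and \eqref{par},
\begin{equation}\label{norm}
|y-\Omega x|+\tfrac23|x|\le\|(y,x)\|\le|y-\Omega x|+\tfrac43|x|.
\end{equation}
So $q(y,x)=x$ is a norm one open map onto $G$, and its kernel is the isometric copy $\{(y,0)\}$ of $\ell_2(A)$. Hence $Z$ is complete and separable, and it is a twisted Hilbert space.

Finally, $\Omega Q_jx$ is supported on $A_j\cup A_{j+1}$. By Lemma \ref{block}(i) and the Cauchy--Schwarz inequality,
\begin{equation}\label{group}
|\Omega Q_jx|\le\sqrt{2B_j}\,|Q_jx|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]\mbox{}

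\claim{A}{Unconditional sequences in $Z$ are Euclidean.}
Let $z_r=(y_r,x_r)$, $r\in R$, be a finite $\lambda$-unconditional sequence with arbitrary norms. Put
$$V=\Big\|\sum\eps_rz_r\Big\|_{L_2},\qquad\sigma^2=\sum|x_r|^2,\qquad\rho^2=\sum|y_r-\Omega x_r|^2.$$
For $J\subseteq R$ write $\sigma_b(J)^2=\sum_J|P_bx_r|^2$ and $\sigma_b=\sigma_b(R)$, so that $\sum\sigma_b^2=\sigma^2$. Define
$$\nabla_b(J)=\Omega_b\Big(\sum_{r\in J}\eps_rP_bx_r\Big)-\sum_{r\in J}\eps_r\Omega_b(P_bx_r),\qquad\nabla=\sum_b\nabla_b(R).$$
We want to bound $\nabla$. By Lemma \ref{block}(i), $\|\nabla_b(J)\|_{L_2}\le3\sigma_b(J)$ for every $J$.

Let $J_b$ consist of the $k_b^3$ indices $r$ for which $|P_bx_r|$ is largest, or of all indices if there are fewer. Split $R$ into
$$R_b^1=\bigcup_{a<b}J_a,\qquad R_b^2=J_b\setminus R_b^1,\qquad R_b^3=R\setminus(R_b^1\cup R_b^2).$$
Lemma \ref{block}(iii), applied to the span of the three corresponding partial sums, gives
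$$\|\nabla_b(R)-\nabla_b(R^1_b)-\nabla_b(R^2_b)-\nabla_b(R^3_b)\|_{L_2}\le4\cdot4^{-b}\sigma_b.$$
We estimate the three pieces in turn.

By \eqref{par}, $\#R_b^1\le m_b$. So Lemma \ref{block}(iii) also gives $\|\nabla_b(R_b^1)\|_{L_2}\le2\cdot4^{-b}\sigma_b$.

The sets $R_b^2$ are pairwise disjoint and $\Omega_b$ is odd. Hence the vectors $\nabla_b(R_b^2)$ are independent and centred, and $\|\sum_b\nabla_b(R_b^2)\|_{L_2}\le3\sigma$.

Applying \eqref{unc} to the $k_b$ coordinates of $P_bq$ gives $\sum_r|P_bx_r|\le2\lambda k_bV$. For $r\notin J_b$ we thus have $|P_bx_r|\le2\lambda k_b^{-2}V$. It follows that
$$\sigma_b(R_b^3)\le2\lambda k_b^{-1/2}V\le2^{-b}\lambda V/6.$$
We use this for $b>b_0=\lceil\log\lambda\rceil$, and $\sigma_b(R_b^3)\le\sigma_b$ for $b\le b_0$. This gives $\sum_b\|\nabla_b(R_b^3)\|_{L_2}\le3\sqrt{b_0}\,\sigma+V/2$. Altogether,
\begin{equation}\label{nabla}
\|\nabla\|_{L_2}\le(5+3\sqrt{b_0})\sigma+V/2.
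\end{equation}

Now $\sum\eps_ry_r-\Omega(\sum\eps_rx_r)=\sum\eps_r(y_r-\Omega x_r)-\nabla$. By \eqref{norm},
$$V\le\rho+\|\nabla\|_{L_2}+\tfrac43\sigma,\qquad\rho\le V+\|\nabla\|_{L_2},\qquad\sigma\le V.$$
With \eqref{nabla}, this shows $V\sim_{C\sqrt{\log2\lambda}}\rho+\sigma$. Also $\rho+\sigma\sim_C(\sum\|z_r\|^2)^{1/2}$ and $\|\sum z_r\|\sim_\lambda V$. Taking $z_r=a_ru_r$ proves (A).

\claim{B}{The estimates for $H_Z$ and $d_n(Z)$ hold.}
Let $E\subseteq Z$ and $\dim E\le n$. Suppose that a linear map $L$ on $qE$ satisfies $|\Omega x-Lx|\le D|x|$, where $D\ge1$. By \eqref{norm}, the Euclidean norm $(|y-Lx|^2+D^2|x|^2)^{1/2}$ on $E$ lies between $\|(y,x)\|/C$ and $CD\|(y,x)\|$. So $E$ is $CD$-Euclidean. By Lemma \ref{block}(iii), the sum of the maps $\Omega_bP_b$ over any set of indices with $m_b\ge n$ is within $|x|/3$ of a linear map on $qE$. It remains to bound the other terms.

Let $b\ge0$ be maximal with $k_1+\dots+k_b\le n$. The subspace $Y=\bigcap_{a\le b}\ker P_aq$ has codimension at most $n$, and $m_a>n$ for $a\ge b+2$. If $E\subseteq Y$, only the term $\Omega_{b+1}P_{b+1}$ is left, and we may take $D=2$. Thus $H_Z(n,C)\le n$.

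For general $E$ let $j=2\log^*n$. Then $n_j\ge n$, so $m_b\ge n$ for all $b>\max I_j$. Each point of $A$ lies in at most two of the sets $A_l\cup A_{l+1}$, so \eqref{group} gives $|\sum_{l\le j}\Omega Q_lx|\le2\sqrt{B_j}|x|$. We may take $D=3\sqrt{B_j}\le6\delta_{\log^*n}$.

\claim{C}{$Z$ fails the compact approximation property.}
We compare averaged traces, following the scheme of Enflo \cite{En} and Davie \cite{Da}. Since $\Phi e_i=w_i$, the functionals
$$f_i(y,x)=y(i)-\langle x,w_i\rangle$$
have norm at most $1$. Define $\kappa_j:G\to Z$ and $p_j:Z\to\ell_2(A_j)$ by $\kappa_jx=(0,Q_jx)$ and $p_j(y,x)=y|_{A_j}$. By \eqref{norm} and \eqref{group}, both have norm at most $3\sqrt{B_j}$. For $T\in\mathcal L(Z)$ put
$$\beta_j(T)=\frac1{N_j}\sum_{i\in A_j}f_i\big(T(e_i,0)\big),\qquad\gamma_j(T)=\frac1{B_j}\tr(qT\kappa_j\Gamma_j).$$
We show that $\gamma_j$ is close to both $\beta_j$ and $\beta_{j+1}$.

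Let $l\in\{j,j+1\}$. For $i\in A_l$, Lemma \ref{block}(i) gives $\Omega Q_jw_i=B_je_i$. Hence the vector $z_i=(B_je_i,Q_jw_i)$ has norm at most $\frac43\sqrt{B_j}$. So the functional $T\mapsto N_l^{-1}\sum_{i\in A_l}f_i(Tz_i)$ has $\mathcal N$-norm at most $\frac43\sqrt{B_j}$. Expanding it, and using $Q_j(\Gamma_{l-1}+\Gamma_l)=\Gamma_j$, we find that it equals
\begin{align*}
&B_j\beta_l(T)+N_l^{-1}\tr(p_lT\kappa_jW_l)-N_l^{-1}\tr(qT\kappa_jW_lW_l^*)\\
&\qquad=B_j(\beta_l-\gamma_j)(T)+N_l^{-1}\tr(p_lT\kappa_jW_l)-\tr(qT\kappa_j\Delta_l).
\end{align*}
Both $W_l$ and $\Delta_l$ have rank at most $K_l$, and $\|W_l\|_{HS}^2\le2B_lN_l$. By \eqref{nuc}, \eqref{par2} and \eqref{random}, the last two terms have $\mathcal N$-norms at most $13K_l^2N_l^{-1/2}\le13$ and $3K_lN_l^{-1/4}\le3$. Therefore $\|\beta_l-\gamma_j\|_{\mathcal N}\le18B_j^{-1/2}$, and
$$\|\beta_{j+1}-\beta_j\|_{\mathcal N}\le36B_j^{-1/2}.$$
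So $(\beta_j)$ converges in $\mathcal N(Z)$ to some $\beta$. Clearly $\beta(\mathrm{Id})=1$. The vectors $(e_i,0)$ are weakly null, so $\beta(T)=0$ for every compact $T$. Since $\beta$ is continuous for uniform convergence on compact sets, (C) follows.
\end{proof}

\section{The property $(H)$ is linear growth}\label{propH}

\begin{theorem}\label{char}
The following conditions on a Banach space $X$ are equivalent.
\begin{enumerate}
\item $X$ has the property $(H)$.
\item There are $K$ and $r$ such that $H_X(n,K)\le n^r$ for all $n$.
\item For every $\eta>0$ there is $K$ such that $H_X(n,K)\le n^\eta$ for all $n$.
\end{enumerate}
\end{theorem}

The passage from (2) to (3) is known; see \cite{CGJ}. The main point is that (1) implies (2). Until that is proved, $X$ has the property $(H)$ and constants may depend on $X$.

\subsection{Removing unconditionality}
Call $(x_i)_{i\le M}$ a \emph{$D$-Riesz sequence} if $\|\sum a_ix_i\|\sim_D|a|$ for all $a$. Such a sequence is only $D^2$-unconditional, so the next estimate does not follow directly from $(H)$.

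\begin{proposition}\label{riesz}
For every $\eta>0$ there is $C$ such that, for all $D\ge2$, every $D$-Riesz sequence in $X$ satisfies
$$\Big\|\sum\eps_ix_i\Big\|_{L_2}\sim_{CD^\eta}\Big(\sum\|x_i\|^2\Big)^{1/2}.$$
\end{proposition}
\begin{proof}
Split the indices into $O(\log D)$ classes on which $\|x_i\|$ varies by a factor at most $2$. The Rademacher average of the whole sequence lies between the maximum and the sum of those of the classes. Normalizing a class makes it $D^2$-Riesz. By the contraction principle, we may therefore assume that $\|x_i\|=1$ for all $i\le M$.

Let $w_1,\dots,w_M$ be the $x_i$ in random order and with random signs, and put $\phi(p)=p^{-1/2}\E\|\sum_{r\le p}w_r\|$. By Kahane's inequality, it suffices to show that $\phi(M)\sim_{CD^\eta}1$. Note that $\sqrt p\,\phi(p)$ is nondecreasing and subadditive.

\claim{A}{If $M\ge M_0$, $D\le\log M$ and $p\le\sqrt{\log M}$, then $\phi(p)\sim_C1$.}
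Take a $1/(20p)$-net of the unit ball of $\ell_\infty^p$ with at most $(Cp)^{2p}$ points. For $a$ in the net and $S\subseteq\{1,\dots,p\}$, choose a norming functional $f$ for $\sum_Sa_rw_r$ that depends only on $(w_r)_{r\in S}$. As $\sum_i|f(x_i)|^2\le D^2$, for $r\notin S$ we have
$$\mathbb P\big(|f(w_r)|>1/(20p)\big)\le400p^2D^2/(M-p).$$
For large $M$, with probability at least $1-M^{-1/2}$ none of these events occurs. In that case
$$\Big\|\sum_{r\in S}a_rw_r\Big\|\le\Big\|\sum_{r\le p}a_rw_r\Big\|+\frac3{20}$$
for all $S$ and all $a$ with $\|a\|_\infty=1$. Taking singletons shows $\|\sum_{r\le p}a_rw_r\|\ge17/20$, and then $(w_r)_{r\le p}$ is $3$-unconditional. Now apply $(H)$. The exceptional event contributes at most $\sqrt p\,M^{-1/2}$ to $\phi(p)$.

\claim{B}{If $C_0(D\log2p)^{13}\le h\le p\le M$, then $\phi(p)\sim_C\phi(h)$.}
The idea that random blocks of logarithmic length form an almost symmetric sequence is due to Gowers \cite{Go}. We need the dependence on $D$, so we give a proof.

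We start with a concentration estimate of Maurey's type \cite[Chapter 7]{MiS}. Consider sequences $(\pm x_{i_1},\dots,\pm x_{i_k})$ with distinct indices from a given set, with the uniform probability and the Hamming distance $d$. If two such sequences differ in $t$ places, their sets of unused indices differ by at most $t$ exchanges. So their random continuations can be coupled to differ in at most $t$ further places. In particular, a $1$-Lipschitz function has martingale increments at most $2$. Now suppose that $|g(w)-g(w')|\le\sqrt{d(w,w')}$ and $u>0$. The function $\tilde g(w)=\min_{w'}(g(w')+d(w,w')/u)$ is $1/u$-Lipschitz, and $0\le g-\tilde g\le u/4$. Azuma's inequality for $\tilde g$ gives
\begin{equation}\label{conc}
\mathbb P(|g-\E g|>u)\le2\exp(-u^4/(32k)).
\end{equation}

Let $m=\lfloor p/h\rfloor$ and $\ell=\log2m$. Since $\phi(p)\sim_2\phi(mh)$, we may assume $p=mh$. Put
$$z_j=h^{-1/2}\sum_{(j-1)h<r\le jh}w_r,\qquad z(a)=\sum_{j\le m}a_jz_j,\qquad N(a)=\E\|z(a)\|.$$
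Then $N$ is invariant under changes of signs, and $N(a)\ge|a|/D$. It is enough to find a realization such that
\begin{equation}\label{goal}
\big|\|z(a)\|-N(a)\big|\le1/(2D)\quad\text{whenever }|a|=1.
\end{equation}
Indeed, $(z_j)$ is then $3$-unconditional with $\|z_j\|\sim_2\phi(h)$, and $(H)$ gives $\sqrt m\,\phi(p)\sim_2\|\sum z_j\|\sim_C\sqrt m\,\phi(h)$.

Round moduli down to a geometric progression, round arguments to a net, and replace very small values by $0$. This gives a set $\mathcal V$ of at most $CD^5\ell$ scalars such that each unit vector $a$ has an approximant $b\in\mathcal V^m$ with
$$|b_j|\le|a_j|,\qquad|a_j-b_j|\le(|a_j|+m^{-1/2})/(32D^2).$$
Both $\|z(\cdot)\|$ and $N$ are $D$-Lipschitz. So \eqref{goal} follows if $|\|z(b)\|-N(b)|\le1/(4D)$ for all $b\in\mathcal V^m$ with $|b|\le1$.

Fix such a $b$, and list the indices $j$ by decreasing $|b_j|$. Let $F_s$ be the conditional expectation of $\|z(b)\|$ given the $w_r$ in the first $2^s-1$ blocks of the list. Then $F_0=N(b)$ and $F_{\lfloor\ell\rfloor}=\|z(b)\|$. Given those first blocks, $F_{s+1}$ is a function of at most $2^sh$ new vectors $w_r$. These vectors, and all the remaining ones, have coefficients at most $(2^sh)^{-1/2}$ in $z(b)$. By the coupling above and the upper Riesz estimate, changing $t$ of the new vectors changes $F_{s+1}$ by at most $3D(2^sh)^{-1/2}\sqrt t$. With $\theta=1/(12D^2\ell)$ and $u=\theta\sqrt{2^sh}$, \eqref{conc} yields
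$$\mathbb P\big(|F_{s+1}-F_s|>1/(4D\ell)\big)\le2\exp(-\theta^42^sh/32).$$
By exchangeability, the random variable $F_{s+1}-F_s$ is determined by the first $2^{s+1}-1$ pairs $(j,b_j)$ of the list and by the number of times $b$ takes each value. So, as $b$ varies, there are at most
$$(m\,\#\mathcal V)^{2^{s+1}}(m+1)^{\#\mathcal V}\le\exp(C2^sD^5\ell^2)$$
such variables. If $C_0$ is large, the union bound over these variables and over $s$ is less than $1$. This proves \eqref{goal} and Claim B.

\medskip
To finish, put $p_0=M$ and $p_{i+1}=\min\{p_i,\lceil C_0(D\log2p_i)^{13}\rceil\}$. Claim B gives $\phi(M)\sim_C\phi(p_2)$, and
$$p_2\le C\max\{D,\log\log4M\}^{26}.$$
If $M$ is large and $D\le\log\log4M$, Claim A applies to $p_2$. Otherwise $p_2\le CD^{26}$, and \eqref{near} gives $\phi(p_2)\sim_{CD^\eta}1$.
\end{proof}

We shall use the proposition in the following random form.

\begin{lemma}\label{indep}
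Let $\eta>0$ and $D\ge2$. Let $F\subseteq X$ carry a Euclidean norm with $|x|\le\|x\|\le D|x|$. Let $\xi_1,\dots,\xi_M$ be independent, symmetric, finitely valued random vectors in $F$ such that
$$\E|\xi_i|^2\ge D^{-2},\qquad\E|\xi_i|^4\le3,\qquad\E|\langle\xi_i,\xi_j\rangle|^2\le\frac1{4M^4D^{32}}\quad(i\ne j).$$
Then $\E\|\sum\xi_i\|^2\sim_{CD^\eta}\sum\E\|\xi_i\|^2$, where $C$ depends only on $X$ and $\eta$.
\end{lemma}
\begin{proof}
Outside an event of probability at most $D^{-16}$, we have $|\langle\xi_i,\xi_j\rangle|\le D^{-8}/(2M)$ for all $i\ne j$. Let $J=\emptyset$ on that event, and $J=\{i:D^{-4}\le|\xi_i|\le D^4\}$ off it. Then $(\xi_i)_{i\in J}$ is $D^6$-Riesz. By Proposition \ref{riesz},
$$\E\Big\|\sum_J\eps_i\xi_i\Big\|^2\sim_{CD^\eta}\E\sum_J\|\xi_i\|^2.$$
The fourth moment bound gives $\E\sum_{i\notin J}|\xi_i|^2\le6MD^{-8}$. Hence both $\E\|\sum_{i\notin J}\eps_i\xi_i\|^2$ and $\E\sum_{i\notin J}\|\xi_i\|^2$ are at most $6MD^{-6}\le\frac12\sum\E\|\xi_i\|^2$. Now $\sum\xi_i$ is distributed as $\sum\eps_i\xi_i$. The upper estimate follows from the triangle inequality. The lower one follows because deleting terms decreases a Rademacher average.
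\end{proof}

\subsection{Reducing the distortion}
We shall add up an array of vectors in two ways, as in Johnson's proof that $(H)$ implies asymptotically Hilbertian \cite[Chapter 14]{P89}. Lemma \ref{indep} lets the array have polynomial size.

\begin{proposition}\label{step}
There is $t_0\ge4$ such that every subspace $Y\subseteq X$ with $t=\tau_n(Y)>t_0$ has a subspace $Y'$ of codimension at most $2n^{369}$ with $\tau_n(Y')\le\sqrt t$.
\end{proposition}
\begin{proof}
For an $n$-tuple $u=(u_i)$ of unit vectors, put $\rho(u)=n^{-1/2}\|\sum\eps_iu_i\|_{L_2}$. There is $\gamma=\gamma(X)$ such that every nonzero subspace $Y'$ contains a tuple with $\max\{\rho(u),1/\rho(u)\}>\tau_n(Y')/\gamma$. To see this, pass to Gaussian averages and use the contraction principle as follows. If $x_1,\dots,x_n$ nearly attain the upper constant, scale them so that $\sum\|x_i\|^2=n$. Repeat $x_i/\|x_i\|$ exactly $\lceil\|x_i\|^2\rceil$ times, pad to $2n$ vectors, and keep the half with the larger average. If they nearly attain the lower constant, scale them so that $\sum\|x_i\|^2=2n$, use $\lfloor\|x_i\|^2\rfloor$ repetitions, and keep any $n$ vectors.

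Let $\mathcal B$ be either the set of tuples in $Y$ with $\rho(u)\ge\sqrt t/\gamma$, or the set of those with $\rho(u)\le\gamma/\sqrt t$. Put
$$L=n^{41},\qquad k=L^9=n^{369},\qquad L_1=L^{17},\qquad\sigma=L^{-4}.$$
It suffices to show, in each case, that some subspace of $Y$ of codimension at most $k$ contains no tuple of $\mathcal B$. Assume the contrary. We have $n\ge t_0^2$. So, for large $t_0$, \eqref{basic} and \eqref{near} give $d_{nL_1}(X)\le n$.

\claim{A}{There is a finitely supported probability on $\mathcal B$ for which $\E\,q_u(f)\le\sigma^2$ for all $f\in B_{X^*}$, where $q_u(f)=\frac1n\sum_i|f(u_i)|^2$.}
Otherwise the Hahn--Banach theorem gives a probability $\mu$ on $B_{X^*}$, with the weak$^*$ topology, such that $\int q_u\,d\mu\ge\sigma^2$ for all $u\in\mathcal B$. Let $T:Y\to L_2(\mu)$ be the evaluation map. Every subspace of $Y$ of codimension at most $k$ then contains a unit vector with $\|Tx\|\ge\sigma$. So we can choose such vectors $x_1,\dots,x_k$ with orthogonal images.

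Give their span a Euclidean norm with $|x|\le\|x\|\le n|x|$, and let $T_0$ be the restriction of $T$ to this span. Then $\|T_0\|_{HS}\le n$. But the orthonormal vectors $h_i=Tx_i/\|Tx_i\|$ satisfy $|T_0^*h_i|\ge\langle Tx_i,h_i\rangle\ge\sigma$. This gives $L=k\sigma^2\le n^2$, which is false.

\claim{B}{There are $u^1,\dots,u^L\in\mathcal B$, lying in a subspace $F\subseteq Y$ with a Euclidean norm $|x|\le\|x\|\le D|x|$, such that $2\le D\le\min\{n,Ct^{1396}\}$ and}
\begin{equation}\label{orth}
\sum_{l\ne l'}\sum_{i,j}|\langle u_i^l,u_j^{l'}\rangle|^2\le L^{-5}.
\end{equation}
Take $L_1$ independent samples $v^l$ from the probability of Claim A. Their span $F$ has dimension at most $nL_1=n^{698}$. By \eqref{basic}, it has a Euclidean norm with $D$ as stated. For this norm, each $q_{v^l}$ is a Hermitian form of Hilbert--Schmidt norm at most $1$, and each $f\in B_{X^*}$ has length at most $n$. Hence $\E_\eps\sup_f|\sum_l\eps_lq_{v^l}(f)|\le n^2\sqrt{L_1}$. By symmetrization,
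$$\E\sup_{f\in B_{X^*}}\frac1{L_1}\sum_lq_{v^l}(f)\le\sigma^2+\frac{2n^2}{\sqrt{L_1}}\le2\sigma^2.$$
Fix a sample for which the supremum is at most $2\sigma^2$. Each functional $\langle\cdot,v^l_j\rangle$ extends to an element of $B_{X^*}$. So if $u^1,\dots,u^L$ are drawn independently from this sample, the left side of \eqref{orth} has expectation at most $2L^2n^2\sigma^2\le L^{-5}$. This proves Claim B.

\medskip
Let $S=(nL)^{-1}\E\|\sum_{i,l}\eps_{il}u_i^l\|^2$. We apply Lemma \ref{indep}, with $\eta=10^{-4}$, to three kinds of families. In each case the moment conditions hold because the vectors are normalized Rademacher sums of vectors of length between $1/D$ and $1$.

By \eqref{orth}, the lemma applies to the rows $n^{-1/2}\sum_i\eps_{il}u_i^l$, $l\le L$. It gives
$$S\sim_{CD^\eta}\frac1L\sum_l\rho(u^l)^2.$$
For fixed $i$ it also applies to $(\eps_{il}u_i^l)_{l\le L}$. So the columns $\zeta_i=L^{-1/2}\sum_l\eps_{il}u_i^l$ satisfy $\E\|\zeta_i\|^2\sim_{CD^\eta}1$. Finally, for $i\ne j$,
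$$\E|\langle\zeta_i,\zeta_j\rangle|^2=L^{-2}\sum_{l,l'}|\langle u_i^l,u_j^{l'}\rangle|^2\le2/L.$$
So the lemma applies to $(\zeta_i)_{i\le n}$, and $S\sim_{CD^{2\eta}}1$. Comparing the two estimates for $S$ and recalling the definition of $\mathcal B$, we get $t\le CD^{3\eta}\le C\sqrt t$. This is false if $t_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
(1) $\Rightarrow$ (2) Let $n\ge2$. Starting from $X$, at most $n$ applications of Proposition \ref{step} produce a subspace $Y$ of codimension at most $n^{371}$ with $\tau_n(Y)\le t_0$. Then $d_n(Y)\le Ct_0^2$.

(2) $\Rightarrow$ (3) For large $n$ apply (2) to $m=\lfloor n^{\eta/r}\rfloor$. We have $n\le m^c$ with $c=\lceil2r/\eta\rceil$. By \eqref{basic}, $d_m(Y)\le K$ implies $d_n(Y)\le CK^{2c}$. For small $n$ take $Y=X$.

(3) $\Rightarrow$ (1) Let $K$ correspond to $\eta=0.1$, and fix an integer $m\ge\max\{2,K^{10}\}$. A finite codimensional subspace $Y$ with $\tau_m(Y)\le K$ has $\tau_n(Y)\le Kn^{0.1}$ for all $n$, by \eqref{basic}. Hence $\tau_n(X)\le Cn^{0.1}$.

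Let $(u_i)_{i\le n}$ be normalized and $\lambda$-unconditional, and put $V=\|\sum\eps_iu_i\|_{L_2}\le Cn^{0.6}$. Take $Y$ of codimension at most $n^{0.1}$ with $d_n(Y)\le K$. An Auerbach basis of $X/Y$ and \eqref{unc} give $\sum_i\operatorname{dist}(u_i,Y)\le C\lambda n^{0.7}$. So we can write $u_i=y_i+v_i$ with $y_i\in Y$ and $\sum\|v_i\|^2\le C\lambda n^{0.7}$. Then $\|\sum\eps_iv_i\|_{L_2}\le C\sqrt\lambda\,n^{0.45}$. Therefore $V\sim_{2K}\sqrt n$ for $n\ge n(\lambda)$, and $\|\sum u_i\|\sim_\lambda V$. The finitely many smaller $n$ only affect the constant.
\end{proof}

\begin{corollary}\label{dual}
The property $(H)$ implies weak cotype $2$. A space $X$ is weak Hilbert if and only if both $X$ and $X^*$ have the property $(H)$.
\end{corollary}
\begin{proof}
By condition (3), every $n$-dimensional subspace has a uniformly Euclidean subspace of codimension at most $\sqrt n$. The rest follows from the results quoted in Section \ref{back}.
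\end{proof}

In particular, weak Hilbert spaces have uniformly Euclidean sections of codimension $o(n)$. This was left open in \cite{JN}.

\section{The threshold for HAPpy spaces}\label{sechappy}

\begin{theorem}\label{happy}
If $d_n(X)=O(\log^*n)$, then every subspace of $X$ has the bounded approximation property. On the other hand, for every $\alpha>1$ there is a twisted Hilbert space $Z$ without the approximation property such that $d_n(Z)=O((\log^*n)^\alpha)$.
\end{theorem}

The second assertion is Theorem \ref{main} with $\delta_j=j^\alpha$. For the first we average nested finite rank projections, as Johnson and Szankowski do \cite{JS}. We shall arrange that the error is a product of two square summable sequences, one in $X$ and one in $X^*$. Two lemmas are needed.

A $1/3$-net shows that an $n$-dimensional subspace of $X$ or of $X^*$ is $2$-normed by a subspace of the other space of dimension at most $50^n$. In particular,
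\begin{equation}\label{dn}
d_n(X^*)\le2d_{50^n}(X).
\end{equation}

\begin{lemma}\label{proj}
Let $E\subseteq X$ and $F\subseteq X^*$ have dimension at most $n$. Put $n'=n+50^n$ and $n''=n+50^{n'}$. There is an operator $P$ on $X$ of rank at most $n'$ such that $P$ fixes $E$ pointwise, $P^*$ fixes $F$ pointwise, and $\|P\|\le8d_{n''}(X)$.
\end{lemma}
\begin{proof}
Choose $F'\supseteq F$ that $2$-norms $E$, and then $E'\supseteq E$ that $2$-norms $F'$, with $\dim F'\le n'$ and $\dim E'\le n''$. Let $d=d_{n''}(X)$, let $Q:X\to(F')^*$ be the restriction map, and let $K=E'\cap\ker Q$.

For $e\in E$ and $k\in K$ we have $\|e\|\le2\|e+k\|$, so $\|k\|\le3\|e+k\|$. Thus $K$ embeds $3$-isomorphically into $E'/E$, which is $d$-Euclidean. This gives a projection $S$ of $E'$ onto $K$ that vanishes on $E$ and has $\|S\|\le3d$. Since $Q(B_{E'})\supseteq\frac12B_{(F')^*}$, we can write $\mathrm{Id}-S=RQ|_{E'}$ with $\|R\|\le2(1+3d)$. The operator $P=RQ$ fixes $E$ and satisfies $QP=Q$, so $P^*$ fixes $F'$.
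\end{proof}

The next lemma is a finite-horizon variant of Pisier's martingale renorming \cite{P75}.

\begin{lemma}\label{chase}
Let $m\in\mathbb N$ and $\Gamma=d_{2^m}(X)$. One can assign to each nonempty convex set $U\subseteq B_X$ a point $u(U)\in U$ so that, whenever $U_0\supseteq\dots\supseteq U_m$,
$$\sum_{i=1}^m\|u(U_i)-u(U_{i-1})\|^2\le10\Gamma^2.$$
\end{lemma}
\begin{proof}
Let $\theta=\Gamma^2/m$. For $x\in B_X$ define
$$\psi(x)=\sup\E\sum_{i=1}^\nu\big(\|M_i-M_{i-1}\|^2-\theta\big).$$
The supremum runs over the dyadic martingales in $B_X$ that start at $x$ and are stopped at a bounded stopping time $\nu\ge0$. Given the past, the next $m$ steps take place in a subspace of dimension at most $2^m$. Increments are orthogonal for any Euclidean norm there, so their squared norms have a conditionally expected sum of at most $\Gamma^2$. Hence
$$\E\sum_{i\le\nu}\|M_i-M_{i-1}\|^2\le\Gamma^2\,\E\lceil\nu/m\rceil\le\Gamma^2+\theta\,\E\nu,$$
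and $0\le\psi\le\Gamma^2$. Joining two martingales by a first step gives
$$\psi\Big(\frac{u+v}2\Big)\ge\frac{\psi(u)+\psi(v)}2+\frac{\|u-v\|^2}4-\theta.$$
Choose $u(U)\in U$ with $\psi(u(U))\ge\sup_U\psi-\theta$, and put $\mu_i=\sup_{U_i}\psi$. The midpoint of $u(U_{i-1})$ and $u(U_i)$ lies in $U_{i-1}$. So
$$\|u(U_i)-u(U_{i-1})\|^2\le2(\mu_{i-1}-\mu_i)+8\theta,$$
and we sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{happy}]
The hypothesis passes to subspaces. So it suffices, given a finite dimensional $E\subseteq X$, to find a finite rank operator of norm at most $6$ that fixes $E$. Fix $m$. Let $u(\cdot)$ and $g(\cdot)$ be the selections of Lemma \ref{chase} for $X$ and $X^*$, with constants $\Gamma$ and $\Gamma^*$. By \eqref{dn}, both constants are $O(\log^*m)$.

We construct operators $P_1,\dots,P_m$ together with finite partitions $\mathcal U_i$ of $B_X$ and $\mathcal W_i$ of $B_{X^*}$ into convex sets. The partitions $\mathcal U_0$ and $\mathcal W_0$ are trivial. At step $i$, Lemma \ref{proj} gives $P_i$ fixing $E$ and all $u(U)$ with $U\in\mathcal U_{i-1}$, and such that $P_i^*$ fixes all $g(W)$ with $W\in\mathcal W_{i-1}$. We then refine the partitions so that $P_i(U)$ and $P_i^*(W)$ have diameter at most $1$ for all $U\in\mathcal U_i$ and $W\in\mathcal W_i$.

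Let $r$ be the rank of $P_i$. Cutting the range by a grid in Auerbach coordinates, each old cell splits into at most $(4r\|P_i\|+2)^{2r}$ convex cells. So each step increases all dimensions and cardinalities by a bounded number of exponentials. Hence there are an absolute integer $c$ and an integer $j_0=j_0(E)$ such that
$$\|P_i\|\le8d_{\tow(j_0+ci)}(X)\le C(j_0+ci).$$

Let $x\in B_X$ and $f\in B_{X^*}$. Let $u_i$ and $g_i$ be the selected points of the cells of $\mathcal U_i$ and $\mathcal W_i$ that contain them. By the choice of the partitions, $|f(P_ix)-g_i(P_iu_i)|\le2$. Since $P_iu_{i-1}=u_{i-1}$ and $P_i^*g_{i-1}=g_{i-1}$,
$$g_i(P_iu_i)=(g_i-g_{i-1})\big(P_i(u_i-u_{i-1})\big)+g_{i-1}(u_i)+g_i(u_{i-1})-g_{i-1}(u_{i-1}).$$
Therefore
$$|f(P_ix)|\le5+\|P_i\|\,\|u_i-u_{i-1}\|\,\|g_i-g_{i-1}\|.$$
Put $\Sigma=\sum_{i\le m}(j_0+ci)^{-1}$ and $T=\Sigma^{-1}\sum_{i\le m}(j_0+ci)^{-1}P_i$. Then $T$ has finite rank and fixes $E$. Lemma \ref{chase} and the Cauchy--Schwarz inequality give
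$$\|T\|\le5+10C\,\Gamma\Gamma^*/\Sigma.$$
As $m\to\infty$, $\Sigma$ grows like $\log m$, while $\Gamma\Gamma^*=O((\log^*m)^2)$. So $\|T\|\le6$ for large $m$.
\end{proof}

\begin{remark}
The same proof covers $d_n(X)=O(\delta_{\log^*n})$ with $\delta_j=j\log2j$, since $\Sigma$ then grows like $\log\log m$. Theorem \ref{main} gives counterexamples for $\delta_j=j(\log2j)^\alpha$ with $\alpha>1$. We do not claim that every divergent series $\sum1/\delta_j$ forces the approximation property.
\end{remark}

\section{A map of the three properties}
The scale of the introduction now reads as follows, with a twisted Hilbert space at each level that does not belong to the level above.
\begin{center}
\begin{tabular}{ccl}
weak Hilbert $\iff$ $X$ and $X^*$ have $(H)$ && $Z(\mathcal T^2)$, from \cite{Su}\\
$\Downarrow$ &&\\
property $(H)$ $\iff$ $H_X(n,K)\le n$ for some $K$ && $Z$, from Theorem \ref{main}\\
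$\Downarrow$ &&\\
asymptotically Hilbertian && $Z(\mathcal J)$, from \cite{MS}
\end{tabular}
\end{center}
Only the top level guarantees the approximation property.

By Corollary \ref{dual}, $Z^*$ fails the property $(H)$. So this property is not self-dual, and $Z$ is not isomorphic to its dual. The first twisted Hilbert spaces not isomorphic to their duals were found recently by Castillo and Corr\^ea \cite{CC}, by a different method. The derived spaces of \cite{MS} are isomorphic to their duals, so among them the two upper levels coincide.

\end{document}
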